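\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tail}{\mathrm{Tail}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks

\begin{document}

\title[Stochastic $p$-Laplace equations with gradient noise]{H\"older continuity and shock formation for stochastic $p$-Laplace equations with gradient noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stochastic equation of $p$-Laplace type
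\[
du=\dive A(x,t,u,\nabla u)\,dt+G(x,t,u,\nabla u)\,dW
\]
with measurable coefficients and with noise of the critical size $|\nabla u|^{p/2}$. For $p>2$ we prove that stochastic parabolicity alone makes every weak solution almost surely H\"older continuous, with a deterministic exponent. For every $1<p<2$ this is false: an explicit bounded solution with smooth initial datum develops a jump in finite time. In this singular range, bounded solutions are still H\"older continuous when the critical part of the noise is small. The proof of regularity rests on Caccioppoli and logarithmic estimates, and on a tail of oscillations adapted from the theory of nonlocal equations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper deals with the pathwise regularity of weak solutions of
\begin{equation}\label{eq}
du=\dive A(x,t,u,\nabla u)\,dt+\sum_{k\ge1}G^k(x,t,u,\nabla u)\,dW^k_t\quad\text{in }Q_T:=D\times(0,T],
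\end{equation}
where $D\subset\R^N$ is bounded and open. The $W^k$ are independent Brownian motions on a filtered probability space $(\Omega,\F,(\F_t),\PP)$ satisfying the usual conditions. The coefficients $A$ and $G=(G^k)$ take values in $\R^N$ and $\ell^2$. They may be random and need only be measurable. For some $1<p<\infty$, $\Lambda\ge1$ and $h\ge0$ we assume
\begin{equation}\label{SA}
A\cdot\nabla u\ge\Lambda^{-1}|\nabla u|^p-h,\qquad |A|\le\Lambda|\nabla u|^{p-1}+h^{\frac{p-1}{p}},
\end{equation}
and
\begin{equation}\label{SG}
\tfrac12|G|^2\le\lambda\,A\cdot\nabla u+h\qquad\text{with }0\le\lambda<1 .
\end{equation}
The requirement $\lambda<1$ is stochastic parabolicity, that is, the coercivity condition of the variational theory \cite{KR,LR}. The model case is
\begin{equation}\label{model}
du=\dive\big(a|\nabla u|^{p-2}\nabla u\big)\,dt+b|\nabla u|^{p/2}\,dW,\qquad \Lambda^{-1}\le a\le\Lambda,\quad b^2\le2\lambda a;
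\end{equation}
see \cite{NS} for existence and moment bounds with noise of this growth. The noise in \eqref{model} scales exactly like the diffusion, so it does not become weaker on small cylinders.

We first recall what is known. Without noise, bounded weak solutions are locally H\"older continuous for every $p>1$. For $p\ne2$ this is due to DiBenedetto \cite{D86} when $p>2$, and to Chen--DiBenedetto \cite{CD} when $p<2$; see also \cite{D93}.

For stochastic equations with measurable coefficients, the work on continuity has centred on $p=2$. Hsu--Wang--Wang \cite{HWW} proved H\"older continuity when the noise does not involve $\nabla u$. For gradient noise, Dareiotis--Gerencs\'er \cite{DG} obtained local boundedness, a weak Harnack inequality, and almost sure continuity at each fixed point, with a null set that depends on the point. Agresti--Sauerbrey--Veraar \cite{ASV} proved pathwise H\"older continuity, with a random exponent, for linear transport noise with $C^{3+\delta}$ coefficients. They point out that the available moment bounds are too weak for the usual iteration over shrinking cylinders. Their substitute, a stochastic flow, needs a noise that is smooth in $x$ and linear in $\nabla u$.

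For nonlinear diffusions there are supremum estimates for equations of porous medium type \cite{DGe}, and gradient estimates for $p$-Laplace systems with regular coefficients and noise of order zero \cite{Br}. We know of no published result on the continuity of solutions under \eqref{SA}--\eqref{SG} when $p\neq2$. We therefore ask whether the theorems of DiBenedetto and Chen--DiBenedetto remain true, almost surely, under stochastic parabolicity. We show that the first does and the second does not.

Our method comes from the work of Shang--Fang--Zhang \cite{SFZ} on mixed local and nonlocal parabolic $p$-Laplace equations, which builds on \cite{DKP}. They reduce the oscillation on an intrinsic cylinder by a logarithmic estimate, obtained with the test function $(u+d)^{1-p}$, followed by a De Giorgi iteration. The influence of distant points is controlled by a tail, which they bound by a weighted sum of the oscillations on all larger balls. Equation \eqref{eq} is local, but such a tail is useful here for another reason. The reduction of oscillation fails at some random scales, and values from larger balls then enter the smaller ones. The tail measures the resulting loss, and it can be computed from $u$ at a single time. This allows us to treat successive scales on disjoint time intervals and to multiply conditional probabilities.

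We only use the values of $A$ and $G$ along the solution, so we adopt the following notion.

\begin{definition}\label{def}
An adapted process $u$ with paths in $C([0,T];L^2(D))\cap L^p(0,T;W^{1,p}(D))$ is a weak solution of \eqref{eq} if there are progressively measurable fields $A$ and $G$, satisfying \eqref{SA} and \eqref{SG} almost everywhere, such that for every $\varphi\in C_c^\infty(D)$, almost surely for all $t\in[0,T]$,
\[
\int_D\big(u(t)-u(0)\big)\varphi\,dx=-\int_0^t\!\!\int_DA\cdot\nabla\varphi\,dxds+\sum_k\int_0^t\!\!\int_DG^k\varphi\,dx\,dW^k_s .
\]
It is locally bounded if, almost surely, it is essentially bounded on compact subsets of $Q_T$.
\end{definition}

No boundary condition and no integrability over $\Omega$ are imposed. We call $N,p,\Lambda,\lambda$ the data. Our first result says that boundedness holds in the same range as without noise.

\begin{theorem}[Local boundedness]\label{thmB}
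If $p>2N/(N+2)$, every weak solution of \eqref{eq} is locally bounded.
\end{theorem}

The next two theorems are the main results. We write $[u]_{\alpha,\mathcal K}$ for the H\"older seminorm on $\mathcal K$ with respect to the Euclidean distance in $(x,t)$.

\begin{theorem}[H\"older continuity]\label{thmH}
There are $p_0=p_0(N,\Lambda,\lambda)<2$ and, for $p<2$, a number $\lambda_0=\lambda_0(N,p,\Lambda)>0$ with the following property. Assume that
\begin{itemize}
\item[(a)] $p>p_0$, which holds for all $\lambda<1$ if $p\ge2$; or
\item[(b)] $1<p<2$ and $\lambda\le\lambda_0$.
\end{itemize}
Then there is $\alpha\in(0,1)$, depending only on the data, such that every locally bounded weak solution of \eqref{eq} belongs almost surely to $C^\alpha_{\rm loc}(Q_T)$. Moreover, for every compact $\mathcal K\subset Q_T$ and every $M>0$,
\begin{equation}\label{moment}
\EE\Big(\one_{\{\|u\|_{L^\infty(Q_T)}\le M\}}\,[u]_{\alpha,\mathcal K}\Big)\le C,
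\end{equation}
where $C$ depends only on the data, $h$, $M$, $\mathcal K$ and $Q_T$.
\end{theorem}

\begin{theorem}[Shock formation]\label{thmS}
Let $N\ge1$, $1<p<2$ and $2(p-1)/p<\lambda<1$, and put $\nu=(1-\lambda)/(2\lambda)$. There is a continuous function $\beta:\R\to[-1,1]$ such that the equation
\begin{equation}\label{shock}
du=\dive\Big(\big(\nu+\tfrac12\beta(u)^2\big)|\nabla u|^{p-2}\nabla u\Big)dt+\beta(u)|\nabla u|^{p/2}\,dW^1_t,
\end{equation}
which satisfies \eqref{SA} and \eqref{SG} with $h=0$, has a solution $u$ on $\R^N\times[0,\infty)$ with the following properties. It is a weak solution on every bounded cylinder, $u(\cdot,0)$ is smooth and deterministic, $|u|\le c_p$ for a constant $c_p>0$, and
\[
u(x,\tau)=c_p\operatorname{sign}x_1
\]
at a stopping time $\tau$ with $0<\tau<\infty$ almost surely.
\end{theorem}

\begin{corollary}
Fix $N\ge1$ and $p>1$. Bounded weak solutions of \eqref{eq} are almost surely continuous for all $\Lambda\ge1$ and all $\lambda<1$ if and only if $p\ge2$.
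\end{corollary}

The proof of Theorem \ref{thmH} does not single out $p=2$, so this value is not excluded, but our subject is $p\ne2$.

If $|G|\le C(1+|\nabla u|^s)$ with $s<p/2$, then \eqref{SG} holds with any $\lambda>0$ for a suitable $h$. Theorem \ref{thmH} then applies for all $1<p<\infty$, however large $C$ is. This covers bounded multiplicative noise and, if $p>2$, transport noise $\sum_kb_k\cdot\nabla u\,dW^k$ with bounded measurable coefficients. By Theorem \ref{thmS}, the condition $s<p/2$ cannot be relaxed to $s=p/2$ when $p<2$.

One question is left open. For $p<2$ our results place the critical value of $\lambda$ in $[\lambda_0,2(p-1)/p]$ when $\Lambda$ is large. We do not determine its exact value.

Section \ref{sec2} contains notation and tools, and Section \ref{sec3} the energy estimates. Theorems \ref{thmB}, \ref{thmH} and \ref{thmS} are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

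\section{Preliminaries}\label{sec2}

Here we fix the notation and collect the analytic and probabilistic facts that we need.

\subsection{Notation}
We write $B_\rho(x_0)$ for an open ball and $B_\rho=B_\rho(0)$. Suprema, infima and oscillations of $u$ are essential ones. Since paths are continuous in $L^2$, a bound that holds almost everywhere in $B\times[t_1,t_2]$ holds almost everywhere in $B$ at every time of $[t_1,t_2]$. We set $p_*=p(1+2/N)$ and
\[
\En(w;B\times I):=\sup_{t\in I}\int_Bw^2\,dx+\int_I\int_B\big(|\nabla w|^p+|w|^p\big)\,dxdt .
\]
Unless stated otherwise, $C\ge1$ depends only on the data, and a subscript indicates further dependence. In Sections \ref{sec2}--\ref{sec4} the constants depend on $\lambda$ only through an upper bound for $1/(1-\lambda)$, and they can be chosen independently of $p$ for $p\in[3/2,2]$.

\subsection{Sobolev inequalities}
The first lemma follows by integrating in time the Gagliardo--Nirenberg inequality $\int|w|^{p_*}dx\le C\|w\|_{W^{1,p}}^p\|w\|_{L^2}^{2p/N}$. The second is a form of Poincar\'e's inequality. See \cite[Chapter I]{D93}.

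\begin{lemma}\label{sob}
If $1\le\rho\le2$ and $Q=B_\rho\times I$, then $\iint_Q|w|^{p_*}dxdt\le C\,\En(w;Q)^{1+p/N}$.
\end{lemma}

\begin{lemma}\label{poin}
If $v\in W^{1,p}(B_3)$ vanishes on at least half of $B_3$, then $\int_{B_3}|v|^pdx\le C\int_{B_3}|\nabla v|^pdx$.
\end{lemma}

\subsection{Probabilistic tools}
For nonnegative random variables we write $X\prec Y$ if
\[
\PP(X>x,\ Y\le y)\le x^{-1}\,\EE\min\{Y,y\}\qquad\text{for all }x>0,\ 0<y\le\infty .
\]
This relation persists if $X$ is decreased, if $Y$ is increased, or if both are multiplied by the same positive constant. The next lemma is Lenglart's inequality \cite{Le}.

\begin{lemma}\label{leng}
Let $X,Y$ be nonnegative continuous adapted processes on $[0,T]$, with $Y$ nondecreasing. Suppose that $X\le Y+M$ for a continuous local martingale $M$ with $M_0=0$. Then $\sup_tX_t\prec Y_T$, and $\EE X_t\le\EE Y_T$ for all $t$.
\end{lemma}

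\begin{proof}
By localization and Fatou's lemma, $\EE(\one_EX_\sigma)\le\EE(\one_EY_\sigma)$ for all $E\in\F_0$ and all stopping times $\sigma\le T$. This gives the second claim. For the first, take $E=\{Y_0\le y\}$ and $\sigma=T\wedge\inf\{t:X_t>x\text{ or }Y_t>y\}$. Then $Y_\sigma\le\min\{Y_T,y\}$ on $E$, and $X_\sigma\ge x$ on $\{\sup_t X_t>x,\ Y_T\le y\}$.
\end{proof}

Let $u$ be a weak solution, $\sigma$ a bounded stopping time, $c$ an $\F_\sigma$-measurable random variable, and $a,\rho>0$. On any cylinder where it is defined, the process
\begin{equation}\label{scale}
\tilde u(x,t)=\pm a^{-1}\big(u(x_0+\rho x,\ \sigma+a^{2-p}\rho^pt)-c\big)
\end{equation}
is a weak solution for the shifted and rescaled filtration and Brownian motions. Its fields are $\pm(\rho/a)^{p-1}A$ and $\pm(\rho/a)^{p/2}G$. Hence the data are unchanged and $h$ becomes $(\rho/a)^ph$. Also, if $E\in\F_0$ has positive probability, then $\one_Eu$ is a weak solution, and so is $u$ under $\PP(\,\cdot\,|E)$.

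The following lemma turns a bound that holds on an event into an almost sure bound.

\begin{lemma}\label{cont}
Let $u$ be a weak solution in $B\times[0,T]$, where $B$ is a ball, and let $-\infty\le c_1\le0\le c_2<\infty$. There is a weak solution $\bar u$ in $B\times[0,\infty)$, with the same data and the same $h$, such that $c_1\le\bar u\le c_2$ and $\bar u(0)\in\{u(0),0\}$ almost surely, and $\bar u=u$ in $B\times[0,T]$ on the event $\{c_1\le u\le c_2\text{ in }B\times[0,T]\}$.
\end{lemma}

\begin{proof}
The set $\mathcal C=\{f\in L^2(B):c_1\le f\le c_2\}$ is closed. After multiplying $u$ by $\one_{\{u(0)\in\mathcal C\}}$ we have $u(0)\in\mathcal C$. Then $\sigma=T\wedge\inf\{t:u(t)\notin\mathcal C\}$ is a stopping time, and $u(t)\in\mathcal C$ for $t\le\sigma$.

Let $S(t)$ be the gradient flow of $\frac1p\int_B|\nabla f|^pdx$ in $L^2(B)$, that is, the $p$-Laplace flow with Neumann conditions. It is a continuous contraction semigroup with trajectories in $L^p_{\rm loc}([0,\infty);W^{1,p}(B))$. It preserves order and constants, hence also $\mathcal C$. Put $\bar u(t)=S((t-\sigma)_+)u(t\wedge\sigma)$. This process is continuous and adapted. After time $\sigma$ it solves the equation with $A=|\nabla\bar u|^{p-2}\nabla\bar u$ and $G=0$, and these fields satisfy \eqref{SA} and \eqref{SG}.
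\end{proof}

\section{Energy estimates}\label{sec3}

This section provides the Caccioppoli inequality and the logarithmic estimate. Let $\psi\in C_c^1(D)$ and $\eta\in C^1([0,T])$ take values in $[0,1]$, and put $\zeta=\psi^p\eta$. If $\Phi\in C^2(\R)$ has bounded second derivative, then
\begin{align}
\int_D\Phi(u)\zeta\,dx\Big|_0^t&+\int_0^t\!\!\int_D\Phi''(u)\big(A\cdot\nabla u-\tfrac12|G|^2\big)\zeta\,dxds\nonumber\\
&=\int_0^t\!\!\int_D\big(\Phi(u)\partial_t\zeta-\Phi'(u)A\cdot\nabla\zeta\big)\,dxds+M_t,\label{ito}
\end{align}
where $M_t=\sum_k\int_0^t\int_D\Phi'(u)G^k\zeta\,dx\,dW^k_s$ is a continuous local martingale.

To see this, argue as in \cite[Section 3]{DG}: mollify the equation in $x$, apply It\^o's formula at each $x$, and integrate against $\zeta$. Almost surely and locally in $x$, the mollifications of $u$ converge in $C_tL^2_x\cap L^p_tW^{1,p}_x$, those of $A$ in $L^{p/(p-1)}$, and those of $G$ in $L^2$. So all Lebesgue integrals converge, and the quadratic variation of the error in $M$ tends to zero. By dominated convergence, \eqref{ito} extends to $\Phi(s)=(s-k)_+^2$ with $\Phi''=2\cdot\one_{\{s>k\}}$.

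From \eqref{SA} and \eqref{SG} we have
\begin{equation}\label{coer}
A\cdot\nabla u-\tfrac12|G|^2\ge\frac{1-\lambda}{\Lambda}|\nabla u|^p-2h .
\end{equation}

\begin{lemma}[Caccioppoli inequality]\label{cacc}
Let $u$ be a weak solution, $k\in\R$ and $w=(u-k)_+$. Put
\begin{align*}
X_t&=\int_Dw^2(t)\zeta(t)\,dx+\int_0^t\!\!\int_D\big(|\nabla w|^p+w^p\big)\zeta\,dxds,\\
Y&=\int_Dw^2(0)\zeta(0)\,dx+\int_0^T\!\!\int_D\Big(w^p\big(\psi^p+|\nabla\psi|^p\big)\eta+w^2\psi^p|\eta'|+h\one_{\{u>k\}}\zeta\Big)dxds .
\end{align*}
Then $\sup_tX_t\prec CY$, and $\EE X_t\le C\,\EE Y$ for all $t$.
\end{lemma}

\begin{proof}
Take $\Phi(s)=(s-k)_+^2$ in \eqref{ito}. By \eqref{SA} and Young's inequality,
\[
2w|A||\nabla\zeta|\le\Big(\frac{1-\lambda}{\Lambda}|\nabla w|^p+h\one_{\{u>k\}}\Big)\zeta+Cw^p|\nabla\psi|^p\eta .
\]
The gradient term is absorbed by means of \eqref{coer}. We multiply by $\Lambda/(1-\lambda)$, add the integral of $w^p\zeta$ to both sides, and apply Lemma \ref{leng}.
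\end{proof}

The next estimate uses the test function of \cite[Lemma 3.2]{SFZ}. The factor $(1+H)^{(2-p)_+}$ in it is what separates the degenerate and singular cases.

\begin{lemma}[Logarithmic estimate]\label{log}
Let $T\le1$, $h\le1$ and $H\ge2$. Let $u$ be a weak solution in $B_4\times[0,T]$ with $0\le u\le H$ almost surely. Then
\[
\EE\int_0^T\!\!\int_{B_3}|\nabla\log(1+u)|^p\,dxdt\le C(1+H)^{(2-p)_+}\log H .
\]
\end{lemma}

\begin{proof}
Use \eqref{ito} with $\eta=1$, with $\psi\in C_c^1(B_4)$ equal to $1$ on $B_3$, and with
\[
\Phi(s)=\frac1{p-1}\int_s^H(1+\xi)^{1-p}\,d\xi\qquad\text{for }0\le s\le H .
\]
On $[0,H]$ we have $\Phi''(s)=(1+s)^{-p}$ and $0\le\Phi\le C(1+H)^{(2-p)_+}\log H$. Moreover
\[
|\Phi'(u)||A||\nabla\zeta|\le C\big(|\nabla\log(1+u)|^{p-1}+1\big)\psi^{p-1}\le\frac{1-\lambda}{2\Lambda}|\nabla\log(1+u)|^p\psi^p+C .
\]
The claim follows from \eqref{coer} and Lemma \ref{leng}.
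\end{proof}

\begin{corollary}\label{corlog}
In Lemma \ref{log} assume also that $H\ge10^3$ and $(1+H)^{2-p}\le2$, and let $\mu>0$. Outside an event of probability at most $C(T\mu)^{-1}(\log H)^{1-p}$, there is $t\in[0,T]$ such that
\[
|\{u(t)<13\}\cap B_3|\le\mu\qquad\text{or}\qquad|\{H-u(t)<13\}\cap B_3|\le\mu .
\]
\end{corollary}

\begin{proof}
Consider a path for which there is no such time, and a time with $u(t)\in W^{1,p}(B_3)$. One of the functions $u(t)$ and $H-u(t)$, call it $f$, is at least $H/2$ on half of $B_3$. Then $v=\big(\log\frac{H}{2(1+f)}\big)_+$ vanishes on half of $B_3$, and $v\ge\log(H/28)\ge\frac12\log H$ on a set of measure larger than $\mu$. Lemma \ref{poin} and integration in time give
\[
T\mu(\log H)^p\le C\int_0^T\!\!\int_{B_3}\big(|\nabla\log(1+u)|^p+|\nabla\log(1+H-u)|^p\big)\,dxdt .
\]
Now apply Lemma \ref{log} to $u$ and $H-u$, and use Markov's inequality.
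\end{proof}

\section{Local boundedness}\label{sec4}

We begin with a De Giorgi iteration in which an event of small probability is discarded at each step. For $p=2$ this device is due to \cite{HWW,DG}.

\begin{lemma}\label{dg}
Let $0<\theta\le1$, $h\le1$, $k\ge1$ and $q=\max\{p,2\}$, and let $u$ be a weak solution in $B_2\times[0,\theta]$. Assume either that $p>2N/(N+2)$, or that $k=1$ and $u\le100$ almost surely. Then for every $z>0$,
\[
\PP\Big(\sup_{B_1\times[\theta/2,\theta]}u>k,\ \ \En(u_+;B_2\times[0,\theta])\le z\Big)\le C\theta^{-1}k^{q-p_*}z^{p/N}.
\]
If $u(0)\le0$ almost surely, then $[\theta/2,\theta]$ may be replaced by $[0,\theta]$.
\end{lemma}

\begin{proof}
For $n\ge0$ set
\[
k_n=k(1-2^{-n}),\quad \rho_n=1+2^{-n},\quad s_n=\tfrac\theta2(1-2^{-n}),\quad w_n=(u-k_n)_+,
\]
and $\En_n=\En(w_n;B_{\rho_n}\times[s_n,\theta])$. On $\{u>k_{n+1}\}$ we have $w_n\ge2^{-n-1}k$. Under either assumption this gives
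\[
1+w_{n+1}^2+w_{n+1}^p\le C2^{np_*}k^{q-p_*}w_n^{p_*}\qquad\text{on }\{u>k_{n+1}\};
\]
note that $p>2N/(N+2)$ means $p_*>q$. Choose $\psi\in C_c^1(B_{\rho_n})$ equal to $1$ on $B_{\rho_{n+1}}$, with $|\nabla\psi|\le C2^n$. Choose $\eta$ equal to $0$ on $[0,s_n]$ and to $1$ on $[s_{n+1},\theta]$, with $|\eta'|\le C2^n/\theta$. Lemma \ref{cacc} at the level $k_{n+1}$ and Lemma \ref{sob} yield
\[
\En_{n+1}\prec C\theta^{-1}k^{q-p_*}b^n\En_n^{1+p/N},\qquad b=2^{p+p_*}.
\]
With $z_n=z(2b)^{-nN/p}$ we obtain
\[
\PP(\En_{n+1}>z_{n+1},\ \En_n\le z_n)\le C\theta^{-1}k^{q-p_*}\frac{b^nz_n^{1+p/N}}{z_{n+1}}\le C\theta^{-1}k^{q-p_*}z^{p/N}2^{-n}.
\]
If $\En_0\le z$ and none of these events occurs, then $\En_n\to0$, so $u\le k$ in $B_1\times[\theta/2,\theta]$. Summing over $n$ proves the first claim. If $u(0)\le0$, take $s_n=0$ and $\eta=1$ instead.
\end{proof}

On short time intervals, the probability that the conclusion fails is smaller than any power of the length of the interval. This fast decay is what will allow a union bound over cylinders.

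\begin{lemma}\label{short}
Let $m\ge1$ be an integer and $m'=m+N(m+1)$. There is $C_m\ge1$ with the following property. Let $0<T\le\theta\le1$ and $h\le1$, let $u$ be a weak solution in $B_3\times[0,T]$, and let $S$ be the event that $u\le100$ in $B_3\times[0,T]$. Then
\begin{equation}\label{short1}
\PP\Big(S\cap\Big\{u(0)\le0\text{ in }B_3,\ \sup_{B_1\times[0,T]}u>2\Big\}\Big)\le C_m\theta^m .
\end{equation}
If $T=\theta$, then also
\begin{equation}\label{short2}
\PP\Big(S\cap\Big\{|\{u(0)>0\}\cap B_3|\le\theta^{m'},\ \sup_{B_1\times[\theta/2,\theta]}u>2\Big\}\Big)\le C_m\theta^m .
\end{equation}
\end{lemma}

\begin{proof}
Multiply $u$ by the indicator of the condition on $u(0)$ and apply Lemma \ref{cont}. We may then assume that $T=\theta$, and that $u\le100$ and the condition on $u(0)$ hold almost surely. For $0\le j\le m'$ put
\[
y_j=\sup_{t\le\theta}\ \EE\,\big|\{u(t)>j/m'\}\cap B_{3-j/m'}\big| .
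\]
For $j<m'$ apply Lemma \ref{cacc} at the level $j/m'$, with $\eta=1$ and with $\psi\in C_c^1(B_{3-j/m'})$ equal to $1$ on $B_{3-(j+1)/m'}$. The corresponding variable $Y=Y_j$ satisfies
\[
y_{j+1}\le C_m\,\EE Y_j,\qquad \EE Y_j\le C_m(\theta^{m'}+\theta y_j).
\]
Since $y_0\le|B_3|$, induction gives $\EE Y_j\le C_m\theta^{j+1}$. The last step, $j=m'-1$, also gives $\En((u-1)_+;B_2\times[0,\theta])\prec CY_{m'-1}$. By Lemma \ref{dg} for $u-1$ with $k=1$, each of the two probabilities is at most
\[
C_m\theta^{m'}z^{-1}+C\theta^{-1}z^{p/N}
\]
for every $z>0$. Take $z=\theta^{N(m+1)}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmB}}]
By \eqref{scale} with $a=1$ and small $\rho$, and a countable covering, it suffices to show that a weak solution in $B_2\times[0,1]$ with $h\le1$ is almost surely bounded in $B_1\times[1/2,1]$. Apply Lemma \ref{dg} to $\pm u$. Let first $k\to\infty$ and then $z\to\infty$, using that $p_*>q$ and that the energy is almost surely finite.
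\end{proof}

\section{Local H\"older continuity}\label{sec5}

The proof of Theorem \ref{thmH} has three steps. We reduce the oscillation at one fixed time with high probability, we estimate the change of the tail over one intrinsic time step, and we iterate. Throughout this section
\[
m=400(N+1)\lceil p\rceil,
\]
and $m'$, $C_m$ are as in Lemma \ref{short}. In case (a) with $p\le2$ we use a value of $C_m$ that serves for all $p\in[3/2,2]$. In case (b) we use one that serves for all $\lambda\le1/2$.

In case (b) the logarithmic estimate is replaced by a comparison with an equation without noise. For this we embed $A$ in a monotone field; a construction with the same purpose appears in \cite{Ba}. We also use the theorem of Chen and DiBenedetto \cite{CD}, \cite[Chapter IV]{D93}, in the following form.

\smallskip
\noindent\emph{Let $1<p<2$, and let $\mathcal A(x,t,\xi)$ be a Carath\'eodory field with $\mathcal A\cdot\xi\ge L^{-1}|\xi|^p$ and $|\mathcal A|\le L|\xi|^{p-1}$. If $v\in C_tL^2_x\cap L^p_tW^{1,p}_x$ is a weak solution of $\partial_tv=\dive\mathcal A(x,t,\nabla v)$ in $B_1\times(0,2)$ and $0\le v\le12$, then $[v]_{\alpha_0,B_{1/2}\times[1/2,1]}\le C_0$, where $\alpha_0>0$ and $C_0$ depend only on $N,p,L$.}

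\begin{lemma}\label{comp}
Let $1<p<2$, $\lambda\le1/2$ and $h\le1$. Let $u$ be a weak solution in $B_4\times[0,1]$ with $0\le u\le12$ almost surely. There is an adapted process $v$ on $B_3\times[0,1]$, with $0\le v\le12$, such that
\begin{equation}\label{close}
\sup_{t\le1}\EE\int_{B_3}|u(t)-v(t)|^2dx\le C(\lambda+h)
\end{equation}
and, almost surely,
\begin{equation}\label{oscv}
\osc_{B_{3\theta^2}}v(t)\le\tfrac18\qquad\text{for }0<\theta\le\theta_*,\quad t\in[\theta/2,\theta].
\end{equation}
Here $C$ and $\theta_*>0$ depend only on $N,p,\Lambda$.
\end{lemma}

\begin{proof}
On $\Sigma=\{|\nabla u|^p>2\Lambda h\}$ the field $A_1=A-\frac1{4\Lambda}|\nabla u|^{p-2}\nabla u$ satisfies
\[
A_1\cdot\nabla u\ge\tfrac1{4\Lambda}|\nabla u|^p,\qquad|A_1|\le3\Lambda|\nabla u|^{p-1}.
\]
Put $e=(A_1\cdot\nabla u)^{-(p-1)/p}A_1$ on $\Sigma$ and $e=0$ elsewhere, so that $|e|\le C$. Define
\[
\mathcal A(\xi)=\tfrac1{4\Lambda}|\xi|^{p-2}\xi+|e\cdot\xi|^{p-2}(e\cdot\xi)\,e .
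\]
This field is progressively measurable, and it is continuous and monotone in $\xi$. It satisfies $\mathcal A(\xi)\cdot\xi\ge\frac1{4\Lambda}|\xi|^p$ and $|\mathcal A(\xi)|\le C|\xi|^{p-1}$. On $\Sigma$ we have $\mathcal A(\nabla u)=A$, and off $\Sigma$ we have $|\nabla u|^p+|A|^{p/(p-1)}\le Ch$. Monotonicity on $\Sigma$ and Young's inequality off $\Sigma$ therefore give
\begin{equation}\label{mono}
(A-\mathcal A(\xi))\cdot(\nabla u-\xi)\ge-Ch\qquad\text{for all }\xi\in\R^N .
\end{equation}
By Lemma \ref{cacc} and \eqref{SG},
\begin{equation}\label{smallG}
\EE\int_0^1\!\!\int_{B_3}|\nabla u|^pdxdt\le C,\qquad\EE\int_0^1\!\!\int_{B_3}|G|^2dxdt\le C(\lambda+h).
\end{equation}

Let $\mathcal V=W^{1,p}_0(B_3)\cap L^2(B_3)$. In the triple $\mathcal V\subset L^2(B_3)\subset\mathcal V^*$ consider
\[
dw=\mathcal N(w)\,dt+\sum_kG^kdW^k,\quad w(0)=0,\qquad\mathcal N(w):=\dive\big(A-\mathcal A(\nabla u-\nabla w)\big).
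\]
The noise is additive, and $-\mathcal N$ is monotone and hemicontinuous. Put $f=1+\|\nabla u\|_{L^p(B_3)}^p$, which lies in $L^1(\Omega\times(0,1))$. Since $p<2$ implies $\|w\|_{L^2}^p\le1+\|w\|_{L^2}^2$, we have
\[
\langle\mathcal N(w),w\rangle\le-C^{-1}\|w\|_{\mathcal V}^p+C\|w\|_{L^2}^2+Cf,\qquad\|\mathcal N(w)\|_{\mathcal V^*}\le Cf^{\frac{p-1}p}+C\|w\|_{\mathcal V}^{p-1}.
\]
These are the hypotheses of the existence theorem for monotone equations \cite[Theorem 4.2.4]{LR}. It gives an adapted solution $w$ with paths in $C_tL^2_x\cap L^p_t\mathcal V$. Put $v=u-w$. By It\^o's formula \cite[Theorem 4.2.5]{LR},
\[
\EE\|w(t)\|_{L^2}^2=\EE\int_0^t\!\!\int_{B_3}\Big(|G|^2-2(A-\mathcal A(\nabla v))\cdot(\nabla u-\nabla v)\Big)dxds .
\]
So \eqref{close} follows from \eqref{mono} and \eqref{smallG}.

Almost every path of $v$ is a weak solution of $\partial_tv=\dive\mathcal A(\nabla v)$ with $v(0)=u(0)$. The functions $(v-12)_+$ and $(-v)_+$ are bounded by $|w|$, so they vanish on the parabolic boundary. The weak maximum principle gives $0\le v\le12$. Finally, for $\theta\le1/6$ the theorem of Chen and DiBenedetto applies to $v(\theta^{1/p}x,\theta t)$. It bounds the oscillation in \eqref{oscv} by $C_0(6\theta)^{\alpha_0}$, which is at most $1/8$ for small $\theta$.
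\end{proof}

The next lemma is the only place where (a) and (b) are used.

\begin{lemma}\label{red}
There are $p_0(N,\Lambda,\lambda)<2$ and $\lambda_0(N,p,\Lambda)>0$ such that under {\rm(a)} or {\rm(b)} the following holds. There are $0<\theta\le1/(16C_m)$, $K\ge2$ and $0<\varepsilon\le1/4$, depending only on the data, such that every weak solution in $B_4\times[0,\theta]$ with $h\le\varepsilon$ satisfies
\[
\PP\Big(0\le u\le K+10\text{ in }B_4\times[0,\theta],\ \ \osc_{B_{\theta^2}}u(\theta)>K-1\Big)\le3C_m\theta^m .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{cont} we may assume that $u$ is defined for all times and that $0\le u\le H:=K+10$ almost surely.

\textbf{Case (a).} Take $\theta=1/(16C_m)$, $\varepsilon=1/4$ and $\mu=\theta^{m'}$. Choose $K\ge10^3$ so large that the bound in Corollary \ref{corlog}, with $T=\theta/2$, is at most $\theta^m$. One value of $K$ serves for all $p\in[3/2,2]$. With this value choose $p_0\in[3/2,2)$ such that $(K+11)^{2-p_0}\le2$. Corollary \ref{corlog} then applies for every $p>p_0$.

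By Fatou's lemma, the set of $f\in L^2(B_3)$ with $|\{f<13\}|\le\mu$ is closed. Let $\sigma$ be the minimum of $\theta/2$ and the first time at which $u$ lies in this set. This is a stopping time. If the first alternative of Corollary \ref{corlog} occurs, then it occurs at time $\sigma$. Apply \eqref{short2} to $13-u(\cdot,\sigma+\cdot)$. Outside an event of probability $C_m\theta^m$, the first alternative implies
\[
u\ge11\quad\text{in }B_1\times[\sigma+\theta/2,\sigma+\theta].
\]
This time interval contains $\theta$, so $\osc_{B_1}u(\theta)\le H-11=K-1$. The second alternative is handled in the same way with $H-u$. The exceptional events have total probability at most $(1+2C_m)\theta^m$.

\textbf{Case (b).} Take $K=2$ and $\theta=\min\{\theta_*,1/(16C_m)\}$. Put $r=\theta^2$ and $s=\theta(1-8^{p-2}r^p)\in[\theta/2,\theta]$. Let $v$ be given by Lemma \ref{comp}, and let $c$ be the mean of $v(s)$ over $B_{3r}$. It is $\F_s$-measurable and lies in $[0,12]$. By \eqref{oscv}, \eqref{close} and Markov's inequality,
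\[
\PP\Big(\big|\{|u(s)-c|>\tfrac14\}\cap B_{3r}\big|>r^N\theta^{m'}\Big)\le C(\lambda+h)r^{-N}\theta^{-m'} .
\]
Choose $\lambda_0=\varepsilon\le1/4$ so small that this is at most $\theta^m$ whenever $\lambda,h\le\lambda_0$. By \eqref{scale}, the two processes
\[
\pm8\big(u(rx,\ s+8^{p-2}r^pt)-c\big)-2
\]
are weak solutions in $B_3\times[0,\theta]$, with $h$ replaced by $(8r)^ph\le1$. They are bounded above by $100$. By \eqref{short2}, we have $|u(\theta)-c|\le1/2$ in $B_r$ outside an event of total probability $(1+2C_m)\theta^m$. Then $\osc_{B_r}u(\theta)\le1=K-1$.
\end{proof}

We now fix $\theta,K,\varepsilon$ as in Lemma \ref{red} and put $\gamma=1+1/K\le3/2$. In the next two lemmas we assume that
\begin{equation}\label{normal}
u\text{ is a weak solution in }B_2\times[0,\infty),\qquad 0\le u\le1\text{ almost surely},\qquad h\le1,
\end{equation}
and we fix $x_0\in B_1$. For a function $f$ on $B_2$ define
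\[
\Tail(f;\rho):=\sup_{l\in\{0,1,2,\dots\}}\ \gamma^{-l}\osc_{B_{\theta^{-l}\rho}(x_0)\cap B_2}f .
\]
This is nondecreasing in $\rho$. It plays the role of the weighted sum that bounds the nonlocal tail in \cite[Lemma 5.1]{SFZ}; compare also the growth conditions in \cite{CCV}.

\begin{lemma}\label{step}
Let $n\ge0$ be an integer, $\omega=\gamma^{-n}$ and $s\ge0$. Let $\rho>0$ satisfy
\begin{equation}\label{rho}
\theta^{-n}\rho\le\varepsilon\omega/K,
\end{equation}
and put $\tau=\theta(\omega/K)^{2-p}\rho^p$ and $B^l=B_{\theta^{-l}\rho}(x_0)\cap B_2$. Let $E\in\F_s$ be an event of positive probability on which $\Tail(u(s);\rho)\le\omega$. Then for every integer $i\ge0$,
\begin{equation}\label{step1}
\PP\Big(\osc_{B^l\times[s,s+\tau]}u>\omega\gamma^{l+6}\text{ for some }l\ge i\ \Big|\ E\Big)\le4C_m\theta^{m(i+1)}.
\end{equation}
Moreover,
\begin{equation}\label{step2}
\PP\big(\Tail(u(s+\tau);\theta^8\rho)>\omega/\gamma\ \big|\ E\big)\le7C_m\theta^m .
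\end{equation}
\end{lemma}

\begin{proof}
We shift time so that $s=0$ and work under $\PP(\,\cdot\,|E)$. Define $\F_0$-measurable intervals $J_l=[c_l,c_l+\omega\gamma^l]$ by
\[
c_l=0\quad(l\ge n),\qquad c_l=\max\Big\{c_{l+1},\ \sup_{B^l}u(0)-\omega\gamma^l\Big\}\quad(l<n).
\]
Since $\osc_{B^l}u(0)\le\omega\gamma^l$, downward induction shows that $u(0)$ takes values in $J_l$ on $B^l$, and that $J_l\subset J_{l+1}$. The lengths of $J_l$ and $J_{l+1}$ differ by $a_l:=\omega\gamma^l/K$. Consider the events
\[
\Omega_l=\big\{\dist(u,J_l)\le3a_l\text{ in }B^l\times[0,\tau]\big\}.
\]
For $l\ge n$ they have probability one, because $J_l\supset[0,1]$.

Let $l<n$. Rescale $u-\max J_{l+1}$ and $\min J_{l+1}-u$ as in \eqref{scale}, with amplitude $a_l$ and radius $\theta^{-l}\rho$. By \eqref{rho}, the new $h$ is at most $1$, and $B_3$ corresponds to a subset of $B^{l+1}$. The interval $[0,\tau]$ becomes an interval of length
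\[
\tau a_l^{p-2}(\theta^{-l}\rho)^{-p}=\theta\,(\gamma^{p-2}\theta^p)^l\le\theta^{l+1}.
\]
Both rescaled solutions are nonpositive at time $0$, and on $\Omega_{l+1}$ they are at most $3\gamma$. Apply \eqref{short1} with $\theta^{l+1}$ in place of $\theta$. On $\Omega_{l+1}$, outside an event of probability $2C_m\theta^{m(l+1)}$, we get $\dist(u,J_{l+1})\le2a_l$ in $B^l\times[0,\tau]$, and hence $\dist(u,J_l)\le3a_l$ there. Considering the largest index at which $\Omega_l$ fails, we find
\begin{equation}\label{fail}
\PP\Big(\bigcup_{l\ge i}\Omega_l^c\Big)\le\sum_{l\ge i}\PP(\Omega_{l+1}\setminus\Omega_l)\le4C_m\theta^{m(i+1)} .
\end{equation}
On $\Omega_l$ the oscillation over $B^l\times[0,\tau]$ is at most $\omega\gamma^l(1+6/K)\le\omega\gamma^{l+6}$. This proves \eqref{step1}.

Next rescale $u-c_1+3a_1$ with amplitude $a_0$ and radius $\rho$. Since $B_{4\rho}(x_0)\subset B^1$, we obtain a weak solution in $B_4\times[0,\theta]$, and $h\le\varepsilon$ by \eqref{rho}. On $\Omega_1$ it lies between $0$ and $(K+6)\gamma\le K+10$. By Lemma \ref{red} and \eqref{fail}, outside an event of probability $7C_m\theta^m$ all the $\Omega_l$ occur and
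\[
\osc_{B_{\theta^2\rho}(x_0)}u(\tau)\le a_0(K-1)\le\omega/\gamma .
\]
In that case consider $B_{\theta^{8-l}\rho}(x_0)\cap B_2$. For $l\le6$ it lies in $B_{\theta^2\rho}(x_0)$, and for $l\ge7$ it lies in $B^{l-7}$. In both cases the oscillation of $u(\tau)$ over it is at most $\omega\gamma^{l-1}$. This proves \eqref{step2}.
\end{proof}

We iterate this lemma along deterministic times. The intrinsic relation between time, radius and oscillation is maintained by letting the radius be random. The counting of good and bad scales is in the spirit of Krylov's square root law \cite{Kr}, which has been used for boundary regularity \cite{Ge}. Set
\[
\rho_0=\varepsilon/K,\qquad\tau_j=\theta K^{p-2}\rho_0^p\,\theta^{9pj}\quad(j\ge0),
\]
and note that $\sum_j\tau_j\le1$.

\begin{lemma}\label{iter}
For all $t\ge1$ and all integers $j\ge0$,
\[
\PP\Big(\osc_{B_{\rho_0\theta^{10j}}(x_0)\times[t,t+\tau_j]}u>\gamma^{6-j/4}\Big)\le5C_m\theta^{mj/36}.
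\]
\end{lemma}

\begin{proof}
Choose $t_0\ge0$ such that the times $t_{k+1}=t_k+\tau_k$ satisfy $t_j=t$. For $0\le n\le k$ put
\[
\rho_{k,n}=\rho_0\,\theta^{9k}\gamma^{n(2-p)/p}.
\]
Then $\tau_k=\theta(\gamma^{-n}/K)^{2-p}\rho_{k,n}^p$ for every $n$. Since $|2-p|\le p$ and $\gamma\le1/\theta$, the radius $\rho_{k,n}$ satisfies \eqref{rho}, and
\begin{equation}\label{radii}
\rho_{k,n}\ge\rho_0\theta^{10k},\qquad\rho_{k+1,n'}\le\theta^{9-|n-n'|}\rho_{k,n}.
\end{equation}
Let $n_k$ be the largest $n\in\{0,\dots,k\}$ with $\Tail(u(t_k);\rho_{k,n})\le\gamma^{-n}$. The value $n=0$ always qualifies, and $n_k$ is $\F_{t_k}$-measurable.

Apply Lemma \ref{step} with $s=t_k$, $\rho=\rho_{k,n}$ and $E=\{n_k=n\}$, whenever $\PP(E)>0$. By \eqref{radii} we have $\rho_{k+1,n+1}\le\theta^8\rho$, so \eqref{step2} gives
\[
\PP(n_{k+1}\le n\mid E)\le7C_m\theta^m .
\]
Outside the event in \eqref{step1} we have $\Tail(u(t_{k+1});\theta^{-i}\rho)\le\gamma^{-(n-i-6)}$. If $n-i-6\ge0$, then $\rho_{k+1,n-i-6}\le\theta^{-i}\rho$ by \eqref{radii}. Hence
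\[
\PP(n_{k+1}\le n-i-7\mid E)\le4C_m\theta^{m(i+1)}\qquad(i\ge0),
\]
and this is trivial if $n-i-6<0$. Put $\chi=\theta^{-m/9}\ge16C_m$. The last two bounds give
\[
\EE\big(\chi^{n-n_{k+1}}\mid E\big)\le\frac1\chi+\frac{7C_m}{\chi^3}+4C_m\sum_{i\ge0}\chi^{i+7-9(i+1)}\le\frac1\chi+\frac{15C_m}{\chi^2}\le\frac2\chi .
\]
Therefore $\EE\chi^{-n_j}\le(2/\chi)^j$, and
\[
\PP(n_j\le j/2)\le(2\chi^{-1/2})^j\le\chi^{-j/4}=\theta^{mj/36}.
\]

On each event $\{n_j=n\}$ with $n>j/2$, apply \eqref{step1} once more, with $s=t$, $\rho=\rho_{j,n}$ and $i=\lfloor j/4\rfloor$. Outside an event of conditional probability $4C_m\theta^{mj/4}$, the oscillation over $B^i\times[t,t+\tau_j]$ is at most $\gamma^{i+6-n}\le\gamma^{6-j/4}$. By \eqref{radii}, $B^i$ contains $B_{\rho_0\theta^{10j}}(x_0)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmH}}]
Assume first \eqref{normal}, and put $d_j=\frac14\min\{\rho_0,\tau_0\}\,\theta^{10pj}$. For each $j$ we can select at most $C\theta^{-10p(N+1)j}$ of the cylinders in Lemma \ref{iter} so that any two points of $B_1\times[1,2]$ within distance $d_j$ lie in a common selected cylinder. Call $j$ bad if the oscillation of $u$ over one of them exceeds $\gamma^{6-j/4}$. Since $m/36\ge10p(N+1)+1$,
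\[
\PP(j\text{ is bad})\le C\theta^j .
\]
Let $J\ge0$ be the least integer such that no $j\ge J$ is bad. Since $\gamma\theta<1$, we have $\EE\gamma^J\le C$.

As $0\le u\le1$, for every $j\ge0$ the oscillation over each selected cylinder of generation $j$ is at most $\gamma^{6+J-j/4}$. Define $\alpha$ by $\theta^{10p\alpha}=\gamma^{-1/4}$. Then $u$ has a representative with
\[
[u]_{\alpha,B_1\times[1,2]}\le C\gamma^J,\qquad\text{and so}\qquad\EE\,[u]_{\alpha,B_1\times[1,2]}\le C .
\]
By continuity in $L^2$, this representative agrees with $u(t)$ for every $t\in[1,2]$.

Now let $u$ be any weak solution in $Q_T$, let $\mathcal K\subset Q_T$ be compact, and let $\mathcal K'$ be a compact neighbourhood of $\mathcal K$ in $Q_T$. Given $M>0$, put $a=2M$. For small $\rho$ we have $(\rho/a)^ph\le1$, and $\mathcal K$ is covered by the interiors, relative to $Q_T$, of finitely many cylinders $B_\rho(y)\times[t-a^{2-p}\rho^p,t]$ such that
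\[
B_{2\rho}(y)\times[t-2a^{2-p}\rho^p,t]\subset\mathcal K'.
\]
On each of the larger cylinders rescale $u+M$ by \eqref{scale}, and apply Lemma \ref{cont} with $c_1=0$ and $c_2=1$. The result satisfies \eqref{normal}, and it coincides with the rescaled solution on the event $\{|u|\le M\text{ in }\mathcal K'\}$. Hence
\[
\EE\big(\one_{\{|u|\le M\text{ in }\mathcal K'\}}[u]_{\alpha,\mathcal K}\big)\le C,
\]
with $C$ as in \eqref{moment}. This implies \eqref{moment}. If $u$ is locally bounded, these events exhaust $\Omega$ up to a null set as $M\to\infty$. Since $\alpha$ depends on neither $M$ nor $\mathcal K$, the proof is complete.
\end{proof}

\section{Shock formation}\label{sec6}

The solution in Theorem \ref{thmS} is a front of fixed shape. Its width is a power of a Bessel process of dimension less than two, and so it reaches zero.

\begin{proof}[\textbf{Proof of Theorem \ref{thmS}}]
Write $W=W^1$. If $|\beta|\le1$, the choice of $\nu$ gives $\frac12\beta^2\le\lambda(\nu+\frac12\beta^2)$. So \eqref{shock} satisfies \eqref{SA} and \eqref{SG} with $h=0$ and $\Lambda=\max\{1/\nu,1+\nu\}$. Put
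\[
\kappa=\frac{2(p-1)}{2-p}\,\nu=\frac{(1-\lambda)(p-1)}{\lambda(2-p)} .
\]
The assumption $2(p-1)/p<\lambda<1$ is equivalent to $0<\kappa<1/2$.

\textbf{Step 1: the profile.} Let
\[
V(\xi)=(1+\xi^2)^{-\frac1{2-p}},\qquad U(\xi)=\int_0^\xi V(s)\,ds,\qquad c_p=U(\infty).
\]
Since $2/(2-p)>2$, the functions $V$, $\xi V$ and $(\xi^2V)'$ are integrable on $\R$. Define $\beta$ on $(-c_p,c_p)$ by
\[
\beta(U(\xi))=-\frac{\xi}{\sqrt{1+\xi^2}},
\]
and extend it continuously by constants. From $V^{p-1}=(1+\xi^2)V$ we get
\begin{equation}\label{ids}
\nu(V^{p-1})'=-\kappa\xi V,\qquad\beta(U)^2V^{p-1}=\xi^2V,\qquad\beta(U)V^{p/2}=-\xi V .
\end{equation}
For $\ell>0$ put $f_\ell(x)=U(x_1/\ell)$, and put $f_0(x)=c_p\operatorname{sign}x_1$. The map $\ell\mapsto f_\ell$ is continuous from $[0,\infty)$ to $L^2_{\rm loc}(\R^N)$. With $\xi=x_1/\ell$ we have
\[
\partial_{x_1}f_\ell=\ell^{-1}V,\qquad\partial_\ell f_\ell=-\ell^{-1}\xi V,\qquad\partial_\ell^2f_\ell=\ell^{-2}(\xi^2V)'.
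\]
Therefore \eqref{ids} yields, for $\ell>0$,
\begin{equation}\label{gen}
\begin{aligned}
\kappa\ell^{1-p}\partial_\ell f_\ell+\tfrac12\ell^{2-p}\partial_\ell^2f_\ell&=\dive\Big(\big(\nu+\tfrac12\beta(f_\ell)^2\big)|\nabla f_\ell|^{p-2}\nabla f_\ell\Big),\\
\ell^{1-p/2}\partial_\ell f_\ell&=\beta(f_\ell)|\nabla f_\ell|^{p/2}.
\end{aligned}
\end{equation}

\textbf{Step 2: the width.} Let $Y\ge0$ be the strong solution of
\[
dY=p\Big(\kappa+\frac{p-1}2\Big)dt+p\sqrt Y\,dW,\qquad Y_0=1 .
\]
Then $4Y/p^2$ is a squared Bessel process of dimension $(4\kappa+2p-2)/p\in(0,2)$. Such a process exists for all times and hits zero almost surely \cite[Chapter XI]{RY}. Let $\tau$ be its first zero, and put $\ell_t=Y_t^{1/p}$. For $0<\delta\le1$, It\^o's formula gives
\begin{equation}\label{reg}
d(Y+\delta)^{\frac1p}=\Big(\kappa+\frac{p-1}2\,\frac{\delta}{Y+\delta}\Big)(Y+\delta)^{\frac1p-1}dt+(Y+\delta)^{\frac1p-1}\sqrt Y\,dW .
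\end{equation}
The square of the last integrand is at most $1+Y$, and $\EE Y_t$ is linear in $t$. So the stochastic integral is a martingale. Taking expectations and letting $\delta\to0$, we obtain
\begin{equation}\label{finite}
\kappa\,\EE\int_0^T\ell_t^{1-p}\,dt\le\EE(1+Y_T)^{1/p}<\infty\qquad\text{for every }T .
\end{equation}
In particular $\ell_t>0$ for almost every $t$. Dominated convergence in \eqref{reg} now gives
\[
d\ell=\kappa\ell^{1-p}\,dt+\ell^{1-p/2}\,dW .
\]

\textbf{Step 3: the solution.} Put $u(\cdot,t)=f_{\ell_t}$. This process is adapted, bounded by $c_p$, and continuous in $L^2_{\rm loc}$. For bounded $D$ we have $\int_D|\nabla f_\ell|^pdx\le C_D\ell^{1-p}$. So $u\in L^p(0,T;W^{1,p}(D))$ almost surely, by \eqref{finite}.

Let $\varphi\in C_c^\infty(\R^N)$ and $g(\ell)=\int f_\ell\varphi\,dx$. Since $\xi V$ and $(\xi^2V)'$ are integrable, $|g'(\ell)|+\ell|g''(\ell)|\le C_\varphi$ for $\ell>0$. Apply It\^o's formula to $g(\ell_t+\delta)$. The drift is bounded by $C_\varphi\ell_t^{1-p}$ and the stochastic integrand by $C_\varphi\ell_t^{1-p/2}$, uniformly in $\delta$. By \eqref{finite} we may let $\delta\to0$, and we find
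\[
dg(\ell_t)=\big(\kappa\ell_t^{1-p}g'(\ell_t)+\tfrac12\ell_t^{2-p}g''(\ell_t)\big)dt+\ell_t^{1-p/2}g'(\ell_t)\,dW_t .
\]
By \eqref{gen} this is the weak formulation of \eqref{shock}. Finally, $u(x,0)=U(x_1)$ is smooth and $u(x,\tau)=c_p\operatorname{sign}x_1$.
\end{proof}

\begin{remark}
For $p=4/3$ we have $\beta(u)=-u$ on $[-1,1]$, and the solution is $u=x_1/\sqrt{x_1^2+\ell_t^2}$.
\end{remark}

\begin{remark}
Shocks occur even in the monotone class, where the variational theory gives well-posedness. Indeed, $u$ solves \eqref{model} with the random coefficients $a=\nu+\frac12\beta(u)^2$ and $b=\beta(u)$. For $\xi,\xi'\in\R^N$ we have
\[
\big(|\xi|^{p-2}\xi-|\xi'|^{p-2}\xi'\big)\cdot(\xi-\xi')\ge\frac{4(p-1)}{p^2}\big(|\xi|^{p/2}-|\xi'|^{p/2}\big)^2 .
\]
Hence \eqref{model} satisfies the monotonicity condition of \cite{KR} when $\lambda\le4(p-1)/p^2$. For $p<2$ this bound is larger than $2(p-1)/p$.
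\end{remark}

\end{document}
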